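\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ques}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}

\title{Closed hypersurfaces $M^m\to\R^{m+1}$ with prescribed mean curvature: A topological approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every non-constant smooth function on a closed connected $m$-manifold, $m\ge2$, is the mean curvature of an immersion into $\R^{m+1}$ in any given regular homotopy class. For surfaces the conformal type can be prescribed as well. For $m=2,3$ we determine all mean curvature functions of the embeddings in each isotopy class. The answer is a trichotomy of Kazdan--Warner type.
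\end{abstract}

\section{Introduction}

It is an old problem of global differential geometry to decide which functions on a closed manifold are curvatures. Kazdan and Warner \cite{KW} settled it for the Gaussian curvature of metrics on surfaces, and reduced the case of scalar curvature to a question about signs. On the extrinsic side, Gluck \cite{Gl} showed that every positive function on $S^m$, $m\geq2$, is the Gau\ss--Kronecker curvature of a convex embedding into $\R^{m+1}$. For the mean curvature we know of no comparable description, even on $S^2$.

For surfaces the problem has an analytic form. By the spinorial Weierstra\ss\ representation \cite{Fr}, a conformal immersion of $(M^2,g)$ into $\R^3$ with mean curvature $H$ gives a nowhere vanishing solution of
\begin{equation}\label{dirac}
D_g\psi=H|\psi|^2\psi ,
\end{equation}
and on $S^2$ the converse holds. Xu \cite{Xu1} used this equation to study the case $M=S^2$ of the following questions. In them $H$ is a function on $M$, not on the ambient space, and the induced metric is one of the unknowns.

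\begin{Ques}
\emph{Which smooth functions $H$ on a closed connected manifold $M^m$ are the mean curvature of an immersion $M\to\R^{m+1}$?}
\end{Ques}
\begin{Ques}
\emph{For which $H$ can the immersion be chosen to be an embedding?}
\end{Ques}

Throughout, $M$ is closed and connected and $m\ge2$. Our first theorem answers Question 1 for all non-constant functions, in every dimension and for every topological type.

\begin{Thm}\label{T1}
Let $f_0:M\to\R^{m+1}$ be an immersion with a unit normal field. Every non-constant $H\in C^\infty(M)$ is the mean curvature of an immersion regularly homotopic to $f_0$.
\end{Thm}

Such an $f_0$ exists exactly when $M$ is stably parallelizable. So the theorem applies, for example, to all orientable $3$-manifolds and all homotopy spheres. It fails for $m=1$, by the four vertex theorem.

For embeddings there are obstructions. In $\R^3$ and $\R^4$ we can list all of them. Call a compact domain in $\R^{m+1}$ \emph{thin} if it has a handle decomposition with all indices at most $m-1$. In $\R^3$ the connected thin domains are the handlebodies.

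\begin{Thm}\label{T2}
Let $m\in\{2,3\}$ and let $f_0:M\to\R^{m+1}$ be an embedding bounding the domain $\Omega$. The mean curvatures of the embeddings isotopic to $f_0$ are exactly
\begin{itemize}
\item[$(1)$] the smooth functions that are positive somewhere, if $f_0(M)$ is isotopic to a round sphere;
\item[$(2)$] the non-constant smooth functions that are positive somewhere, if $\Omega$ is thin but $f_0(M)$ is not isotopic to a round sphere;
\item[$(3)$] the smooth functions that change sign, if $\Omega$ is not thin.
\end{itemize}
\end{Thm}

For immersed surfaces we can also prescribe the conformal type.

\begin{Thm}\label{T3}
Let $(M^2,g)$ be oriented, let $f_0:M\to\R^3$ be an immersion and let $H\in C^\infty(M)$ be non-constant. There are a diffeomorphism $\phi$ isotopic to the identity and a conformal immersion of $(M,g)$, regularly homotopic to $f_0$, with mean curvature $H\circ\phi$. In particular, for every spin structure there is such a $\phi$ for which $D_g\psi=(H\circ\phi)|\psi|^2\psi$ has a smooth solution without zeros.
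\end{Thm}

\begin{Cor}\label{C}
A smooth function on $S^m$, or on a closed connected orientable surface, is the mean curvature of an immersion if and only if it is not identically zero. A smooth function on $S^m$ is the mean curvature of an embedding if and only if it is positive somewhere.
\end{Cor}

\begin{Rem}
Three things are not claimed. First, $\phi$ cannot be omitted from Theorem \ref{T3}. On the round sphere every solution of \eqref{dirac} satisfies $\int X(H)|\psi|^4=0$ for all conformal vector fields $X$ \cite{AHO}, and we do not characterize the functions for which $\phi=\id$ is possible. Second, Theorem \ref{T1} says nothing about constant $H$. Third, for $m\ge4$ our proof of Theorem \ref{T2}, combined with \cite{LM1}, gives everything except the realization of strictly positive functions in case (2). That case remains open.
\end{Rem}

The earlier existence results for \eqref{dirac} that are closest to ours concern the sphere and keep $\phi=\id$, so they are not contained in our theorems. Isobe \cite{Is} and Isobe--Xu \cite{IX} treat functions close to a constant. Anderson \cite{An} obtains branched immersions, with $H>0$ prescribed up to an affine function. Xu \cite{Xu1} obtains embeddings under pinching and topological conditions on the upper level sets of $H$. See \cite{LT,Xu2} for recent work on the analogue of \eqref{dirac} on $S^m$.

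The main step towards Theorem \ref{T1} is the following result.

\begin{Thm}\label{T4}
For every $\eps>0$, every immersion $M\to\R^{m+1}$ with a unit normal field is regularly homotopic to an immersion whose mean curvature satisfies $|H-1|<\eps$.
\end{Thm}

Lawson and Michelsohn studied the one-sided inequality $H>0$, for embeddings by surgery \cite{LM1} and for immersions by a construction they call frizzing \cite{LM2}. Theorem \ref{T4}, and Proposition \ref{emb} for embeddings in $\R^3$ and $\R^4$, replace positivity by arbitrarily sharp pinching. Closed examples with $H\equiv1$ are known for surfaces of every genus \cite{We,Ka1,Ka2} and for special manifolds of higher dimension, see for instance \cite{HTY}.

There are three difficulties. The first is that the linearized mean curvature operator of a closed hypersurface is never surjective. Following \cite{KW}, we approximate in $L^p$ by rearrangements $H\circ\phi$. We do so in families and remove the cokernel by a fixed point argument, in the spirit of \cite{Gl}. The second is that a two-sided bound on $H$ forbids very thin tubes and very small loops. We keep the size of these features fixed and dilate everything else. The pages of an open book are wound many times around a cylinder, and the resulting branching along the binding is removed by perturbing a solution of \eqref{dirac} off its nodal set. The third is that an even-dimensional manifold need not have an open book. We reach it by surgery along spheres of codimension two, which in general must cross the binding.

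Section \ref{S2} fixes notation and recalls known results. Section \ref{S3} treats nodal sets and surfaces. Theorem \ref{T4} and its embedded counterpart are proved in Section \ref{S4}, and the other results in Section \ref{S5}. The rearrangement lemma is proved in the Appendix.

\section{Notation, definitions and known results}\label{S2}

\subsection{Immersions and framings}

An immersion $f$ of codimension one always carries a unit normal $\nu$, which is transported along regular homotopies. In statements about embeddings $\nu$ is the outer normal. In every dimension we put
\[
H_f=\tfrac12\operatorname{tr}(df^{-1}\circ d\nu).
\]
Thus the unit sphere and the cylinder of radius $\frac12$ in $\R^3$ have $H=1$, and so do their products with Euclidean spaces. Since $H_{\lambda f}=H_f/\lambda$, our theorems do not depend on the normalization. We call $f$ \emph{$\eps$-CMC} if $|H_f-1|<\eps$.

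A \emph{framing} of $M$ is a trivialization $\Phi:TM\oplus\R\to\R^{m+1}$. We write $\one$ for the unit section of the summand $\R$. An immersion has the framing $\Phi_f=df\oplus\nu$.

\begin{Thm}[Smale--Hirsch \cite{Hi,EM}]\label{SH}
Let $B$ be compact and $\dim B<\dim Q$. Then $f\mapsto df$ is a weak homotopy equivalence from the immersions $B\to Q$ to the bundle monomorphisms $TB\to TQ$. The same holds relative to a given immersion of a collar of $\partial B$.
\end{Thm}

In particular, immersions with homotopic framings are regularly homotopic. For $w\in\pi_m(SO(m+1))$, let $\Phi+w$ be the framing obtained by twisting $\Phi$ by $w$ inside a ball. Let $\tau\in\pi_m(SO(m+1))$ be the clutching class of $TS^{m+1}$. The fibration $SO(m+1)\to SO(m+2)\to S^{m+1}$ gives the following, see \cite[\S23]{St}.

\begin{Lem}\label{stable}
Two framings that become homotopic after adding a trivial line differ by a multiple of $\tau$. If $m$ is even, then $2\tau=0$. If $m$ is odd, adding $\tau$ changes the degree of $\Phi(\one):M\to\R^{m+1}\setminus0$ by $\pm2$.
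\end{Lem}

\subsection{The spinorial Weierstra\ss\ representation}

In a complex coordinate $z$, equation \eqref{dirac} with $H=1$ becomes
\begin{equation}\label{loc}
(\partial_{\bar z}\psi_1,\ \partial_z\psi_2)=Q(\psi):=\tfrac12|\psi|^2(\psi_2,\,-\psi_1).
\end{equation}
A solution on a disc determines a map $f$ to $\R^3$, up to translation, by
\[
f_z=\big(\tfrac i2(\bar\psi_2^2+\psi_1^2),\ \tfrac12(\bar\psi_2^2-\psi_1^2),\ \psi_1\bar\psi_2\big).
\]
It induces the metric $|\psi|^4|dz|^2$, and off the zeros of $\psi$ it is a conformal immersion with $H=1$ \cite{Fr,Ta}. If $g$ and $s$ are holomorphic and $g'=s^2$, then
\begin{equation}\label{sph}
\psi=\frac{\sqrt2}{1+|g|^2}\,(s,\,-g\bar s)
\end{equation}
solves \eqref{loc}. The associated map is $\iota\circ g$, where $\iota$ is a fixed conformal diffeomorphism of $\C\cup\{\infty\}$ onto the unit sphere.

On a Riemann surface, $\psi_1$ and $\bar\psi_2$ are sections of a square root of the canonical bundle, the spin structure induced by $f$. Every spin structure on a closed oriented surface is induced by an immersion. Two immersions, with the normals given by the orientation, are regularly homotopic if and only if they induce the same spin structure \cite{Pi,KS}. We write $\ft(f)$ for the point of Teichm\"uller space defined by the induced metric. It depends smoothly on $f\in C^1$, because the Teichm\"uller class depends holomorphically on the Beltrami coefficient in $L^\infty$.

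\subsection{Open books}

An \emph{open book} $(K,\theta)$ on $M$ consists of a closed submanifold $K$ with a tubular neighbourhood $K\times\C$, and a fibre bundle $\theta:M\setminus K\to\R/2\pi\mathbb Z$ with $\theta(k,z)=\arg z$ on that neighbourhood. One calls $K$ the binding and the fibres the pages.

\begin{Thm}[\cite{Al,Wi,Qu}]\label{OB}
A closed oriented $m$-manifold has an open book if $m\geq3$ is odd. It also has one if $m\ge6$ and it is simply connected with signature zero.
\end{Thm}

In dimension four we use a theorem of Wall \cite{Wa} instead. A closed simply connected spin $4$-manifold of signature zero becomes diffeomorphic to some $\#_k(S^2\times S^2)$ after connected sum with enough copies of $S^2\times S^2$. This manifold is $\partial(P\times D^2)$ with $P=\natural_k(S^2\times[0,1])$, so it has an open book.

\subsection{Slowly varying families}

Let $a:B^{m-k}\to\R^{m+1}$ be an immersion with an orthonormal normal frame, regarded as a family of linear isometries $E_b:\R^{k+1}\to\R^{m+1}$. Let $y_b$, $b\in B$, be a smooth family of immersions of a $k$-manifold into $\R^{k+1}$. Put
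\[
F(b,p)=a(b)+E_b\,y_b(p),\qquad
\omega=|\nabla E|+|\nabla^2E|+|\nabla y|+|\nabla^2y|+|\nabla d_py|,
\]
where $\nabla$ denotes differentiation along $B$ in the metric induced by $a$.

\begin{Lem}\label{slow}
Suppose that the $2$-jet of $y_b$ at $p$ lies in a given compact set of jets of immersions. If $\omega(b,p)$ is small, then $F$ is an immersion at $(b,p)$, and there $H_F=H_{y_b}+O(\omega)$ and $\Phi_F=da\oplus E_b\Phi_{y_b}+O(\omega)$. The constants depend only on the compact set.
\end{Lem}
\begin{proof}
The second fundamental form of $a$ is bounded by $|\nabla E|$. So in normal coordinates $\xi$ at $b$, the $2$-jet of $F$ differs by $O(\omega)$ from that of the product $a(b)+da(\xi)+E_by_b(p)$.
\end{proof}

We also need a variant. Let $A$ be an immersion of a compact $(m-1)$-manifold, and let $(n_1,n_2)$ be sufficiently $C^0$-close to an orthonormal normal frame of $A$. Then the \emph{tube}
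\begin{equation}\label{tube}
\lambda A+\tfrac12(n_1\cos\vartheta+n_2\sin\vartheta)
\end{equation}
is $\eps$-CMC for large $\lambda$. Indeed, as $\lambda\to\infty$ it converges locally to products of $\R^{m-1}$ with nearly round ellipses.

\section{Removal of the nodal set}\label{S3}

A branch point of odd local degree is a limit of Enneper-type surfaces, as noted in \cite{An}. The next lemma removes such points in families, with control of the mean curvature.

\begin{Lem}\label{branch}
Let $g$ and $s$ be holomorphic near the disc $\{|z|\le r\}$, with $g'=s^2$, $|g|\le1$, and $s\neq0$ for $|z|\geq r/2$. Suppose that $r$ is small in terms of $\sup|s|$. Then there are maps $f_\alpha$ of the disc, depending smoothly on small $\alpha\ge0$ and on any parameters in $g$, with $f_0=\iota\circ g$ and $f_\alpha=f_0$ near the boundary. For $\alpha>0$ the map $f_\alpha$ is an immersion, and it is conformal with $H=1$ on $\{|z|\le r/2\}$.
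\end{Lem}
\begin{proof}
Let $\psi$ be given by \eqref{sph}. Let $T$ be the pair of Cauchy transforms on the disc that is right inverse to $(\partial_{\bar z},\partial_z)$. Its norm on $C^0$ is $O(r)$. For small $r$ the map $\xi\mapsto T(Q(\psi+\xi)-Q(\psi))$ therefore has Lipschitz constant at most $\frac1{10}$ on the unit ball of $C^0$. So for small $\alpha$ the equation
\[
\xi=(0,\alpha)+T\big(Q(\psi+\xi)-Q(\psi)\big)
\]
has a unique solution in this ball, and $\|\xi-(0,\alpha)\|_{C^0}\le\alpha/9$. The spinor $\psi+\xi$ solves \eqref{loc}. By the implicit function theorem and elliptic regularity, it is smooth in the open disc jointly with all parameters.

For $\alpha>0$ we have $|\xi_2|>|\xi_1|$, whereas $|\psi_2|=|g||\psi_1|\le|\psi_1|$. Hence $\psi+\xi$ has no zero. Let $\tilde f_\alpha$ be the associated map with $\tilde f_\alpha(0)=f_0(0)$. Interpolate from $\tilde f_\alpha$ to $f_0$ by a fixed cut-off on $r/2\le|z|\le3r/4$, where $f_0$ is an immersion.
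\end{proof}

Note that $H_{f_\alpha}\to1$ uniformly as $\alpha\to0$. Rotations of the sphere act on $g$ by M\"obius transformations and preserve the property that $g'$ is a square. So the lemma applies near every point at which a meromorphic function has odd local degree. The construction of such functions from spinors is taken from Artebani and Pirola \cite{AP}. We need it in families.

\begin{Lem}\label{odd}
Let $X$ be a closed Riemann surface of genus $\gamma$ with a spin structure $\mathcal S$. Let $(X_t,\mathcal S_t)$ be its deformation over a neighbourhood of $t_0=[X]$ in Teichm\"uller space. For $t$ near $t_0$ there is a smooth family of non-constant holomorphic maps $g_t:X_t\to\C\cup\{\infty\}$ such that $dg_t$ is the square of a meromorphic section of $\mathcal S_t$.
\end{Lem}
\begin{proof}
Fix $p\in X$. For $l>2\gamma$ the space $V_l=H^0(X,\mathcal S(lp))$ has dimension $l$. The map
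\[
P:V_l\to H^1(X\setminus p;\C)\cong\C^{2\gamma},\qquad P(s)=[s^2],
\]
is homogeneous quadratic, so it has a zero $s\ne0$.

On the affine curve $X\setminus p$ every cohomology class is represented by a regular algebraic $1$-form $\beta$. There is a regular function $h$ such that $\beta-dh$ vanishes on the zero divisor of $s$. Then $(\beta-dh)/2s$ lies in some $V_l$, and $dP_s$ maps it to $[\beta]$. So we can choose $l$ such that $dP_s$ is already surjective on $V_{l-1}$. Near $s$, the set $P^{-1}(0)\subset V_l$ is then a manifold not contained in $V_{l-1}$. Moving $s$ slightly in this manifold, we may assume that its pole has order exactly $l$.

Extend $p$ to a holomorphic section of the family. The spaces $V_l$ of the nearby surfaces form a vector bundle, since the corresponding $H^1$ vanish. The implicit function theorem gives sections $s_t$ with $[s_t^2]=0$. Their poles have constant order, so suitable primitives $g_t$ of $s_t^2$ form a smooth family of maps to the sphere.
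\end{proof}

\begin{Prop}\label{surf}
Let $X$ be a closed Riemann surface, $f_0:X\to\R^3$ an immersion and $\eps>0$. Then $f_0$ is regularly homotopic to an $\eps$-CMC immersion $f$ such that $\ft(f)=[X]$ and $u\mapsto\ft(f+u\nu)$ has surjective differential at $u=0$.
\end{Prop}
\begin{proof}
Apply Lemma \ref{odd} to the spin structure $\mathcal S$ of $f_0$. Modify $\iota\circ g_t$ by Lemma \ref{branch} in small coordinate discs about the branch points of $g_{t_0}$. For $t$ near $t_0$ and small $\alpha>0$ this gives $\eps$-CMC immersions $f_{t,\alpha}$ of $X_t$. They induce $\mathcal S_t$ outside the discs, and hence everywhere.

The Beltrami coefficient of $f_{t,\alpha}$ on $X_t$ is supported in the cut-off annuli. It tends to zero with its $t$-derivative as $\alpha\to0$. So $t\mapsto\ft(f_{t,\alpha})$ converges to the identity in $C^1$. For small $\alpha$ it takes the value $t_0$ at a point where its differential is invertible. Tangential variations do not change $\ft$, so the corresponding immersion $f$ has the required surjectivity.

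Finally, $(f,\nu)$ and $(-f,-\nu)$ have the same metric, mean curvature and spin structure, but their normals define opposite orientations. One of them is regularly homotopic to $f_0$.
\end{proof}

This proves Theorem \ref{T4} for $m=2$.

\section{Hypersurfaces with almost constant mean curvature}\label{S4}

In this section $\eps>0$ is fixed. Since it is arbitrary, it suffices to construct hypersurfaces that are $C\eps$-CMC for an absolute constant $C$.

\subsection{Caps and necks}

As in the gluing constructions of Kapouleas \cite{Ka1}, the basic pieces are made from spheres and Delaunay surfaces.

\begin{Lem}\label{cap}
There is an embedded $\eps$-CMC surface of revolution $\mathcal C\subset\R^3=\C\times\R$, diffeomorphic to a plane, that begins with an upper unit hemisphere and ends in a downward half-cylinder of radius $\frac12$. For each odd $N\geq1$ there are an $\eps$-CMC immersion $Y_N:\C\to\R^3$ and a number $r_N>0$ with
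\[
Y_N(re^{i\theta})=(\tfrac12e^{iN\theta},-r)\qquad\text{for }r\ge r_N .
\]
\end{Lem}
\begin{proof}
For $a\in[\frac12,1]$ let $\varrho_a$ be the radius, as a function of depth, of the surface of revolution with $H=1$, $\varrho_a(0)=a$ and $\varrho_a'(0)=0$. This is the unit sphere for $a=1$, the cylinder for $a=\frac12$, and a periodic unduloid otherwise. On $[0,\frac12]$ it depends smoothly on $a$.

Choose $1=a_0>\dots>a_l=\frac12$ with small gaps. Start with the upper hemisphere and interpolate from $\varrho_{a_0}$ to $\varrho_{a_1}$ on $[0,\frac12]$ by a fixed cut-off. Follow $\varrho_{a_1}$ to a later maximum, interpolate to a translate of $\varrho_{a_2}$, and continue in this way. This gives $\mathcal C$. To obtain $Y_N$, take the $N$-fold cover of $\mathcal C$ branched at the tip and apply Lemma \ref{branch} to $g=z^N$.
\end{proof}

Let $k\ge2$, and let $u$ be a function near $0\in\R^k$ with $u(0)=0$ and $du(0)=0$. Write $H_u$ for the mean curvature of its graph with the upward normal. The spherical cap $v(x)=\sqrt{k^2/4-|x|^2}-k/2$ has $H_v=1$.

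\begin{Lem}\label{neck}
For small $\delta>0$ the graph of $u$ can be changed over $\{|x|\le\delta\}$ so that it equals the graph of $v$ over $\{|x|\le\delta^2\}$. The graphs of $v$ and $-v$ over $\{|x|\le\delta^2\}$ can be replaced by an embedded $\eps$-CMC neck of revolution. Both operations depend smoothly on the data. If $\delta$ is small in terms of $\eps$ and $\|u\|_{C^3}$, the changed graph satisfies $|H-1|<|H_u(0)-1|+\eps$ over $\{|x|\le\delta\}$.
\end{Lem}
\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_\delta=\chi(\log|x|/\log\delta)$ and $\tilde u=\chi_\delta u+(1-\chi_\delta)v$. We have $|x||d\chi_\delta|+|x|^2|d^2\chi_\delta|\le C/|\log\delta|$. So on $\{|x|\le\delta\}$, as $\delta\to0$,
\[
d\tilde u=o(1),\qquad d^2\tilde u=\chi_\delta\, d^2u(0)+(1-\chi_\delta)\,d^2v(0)+o(1).
\]
Hence $H_{\tilde u}-1=\chi_\delta(H_u(0)-1)+o(1)$.

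For small $\sigma>0$ define a radial function $h$ by
\[
h'/\sqrt{1+h'^2}=2r/k+\sigma r^{1-k},
\]
with $h=0$ at the least radius where the right side equals $1$. The graphs of $\pm h$ form a smooth Delaunay neck with $H=1$. As $\sigma\to0$, $h$ tends smoothly to $-v$ on $\delta^2/2\le r\le\delta^2$. Interpolate there by a cut-off, taking for $\sigma$ a sufficiently small smooth positive function of $\delta$.
\end{proof}

\begin{Cor}\label{sum}
Let $f$ and $f'$ be $\eps$-CMC immersions of $M$ and $S^m$. Suppose that $\Phi_{f'}$ differs from the framing of the round sphere by $w\in\pi_m(SO(m+1))$. Then $M$ has a $2\eps$-CMC immersion with framing homotopic to $\Phi_f+w$.
\end{Cor}
\begin{proof}
Use Lemma \ref{neck} with $k=m$ to create a spherical cap in each hypersurface. Move the caps into external contact and insert the neck. If $f'$ is round, this replaces a cap of $f$ by an embedded disc of revolution and does not change the regular homotopy class. In general the framing differs from this one by $w$ on the added disc.
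\end{proof}

For $k=2$, let $\cN_\delta u$ be the surface that follows the graph of $u$ for $|x|\ge\delta$, passes through the neck of Lemma \ref{neck}, and continues along an upside-down copy of $\mathcal C$. It ends in a half-cylinder about the positive $x_3$-axis, which does not depend on $u$ or $\delta$.

Now let $f$ be an $\eps$-CMC hypersurface and $S$ a closed submanifold of codimension two in its domain. Let $a=f|_S$, and let $\hat E=(n_1,n_2,\nu)$ be an orthonormal normal frame of $a$. Near $S$ the hypersurface has the form $a(s)+\hat E_s(x,u_s(x))$, with $u_s(0)=0$ and $du_s(0)=0$. We call the $u_s$ the \emph{slices} and put
\[
\omega_S=|\nabla\hat E|+|\nabla^2\hat E|+\|\nabla u_s\|_{C^1}+\|\nabla^2u_s\|_{C^0}.
\]
To \emph{graft along $S$} is to replace the graph of each $u_s$ by $\cN_{\delta(s)}u_s$, cut off at a fixed height. Lemmas \ref{slow} and \ref{neck} give the following statement, which is pointwise in $s$.

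\begin{Lem}\label{graft}
Suppose that $u_s$ is defined for $|x|\le1/C$ and $\|u_s\|_{C^3}\le C$. There is $\delta_0=\delta_0(C,\eps)$ with the following property. If $0<\delta_1\le\delta(s)\le\delta_0$, and $\omega_S+|\nabla\delta|+|\nabla^2\delta|$ is small at $s$ in terms of $C$, $\eps$ and $\delta_1$, then the grafted hypersurface is $4\eps$-CMC over $s$.
\end{Lem}

Indeed, Lemma \ref{slow} gives $|H_{u_s}(0)-1|<2\eps$, so the new part of $\cN_\delta u_s$ is $3\eps$-CMC. A second application of Lemma \ref{slow} gives the claim.

\subsection{Embeddings}

\begin{Prop}\label{emb}
Let $m\in\{2,3\}$. The boundary of a connected thin domain $\Omega\subset\R^{m+1}$ is isotopic to an embedded $4\eps$-CMC hypersurface.
\end{Prop}
\begin{proof}
We may assume that there is one $0$-handle. The handles of index at most $m-2$ form a product $B\times D^2$, where $B$ is an interval if $m=2$ and a planar surface if $m=3$. Let $S$ be the union of the attaching spheres of the remaining handles. Since $2(m-2)<m$, general position makes $S$ disjoint from $\partial B\times\{0\}$, so we can push it into $\operatorname{int}B\times S^1$. We may assume that its projection $b:S\to B$ is injective if $m=2$, and an immersion with transverse double points if $m=3$. After an isotopy along the circles, the two points of $S$ over each double point are antipodal.

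Identify $B$ with $B\times\{0\}\subset\R^{m+1}$, and extend the cores of the remaining handles radially to $B$. This gives a map $A$ of a union $W$ of $(m-1)$-discs with $\partial W=S$, which embeds $\operatorname{int}W$ in the complement of $B$. By uniqueness of tubular neighbourhoods we may assume that $A(s,t)=b(s)+t\nu(s)$ on a collar of $S$, where $\nu(s)$ is a unit normal of $B$. We may also assume that near $\partial B$ the manifold $B$ consists of straight segments orthogonal to $\partial B$. Up to isotopy, $\Omega$ is the union of thin tubular neighbourhoods of $B$ and $A(W)$, with corners rounded.

Let $\lambda$ be large. Take the tube \eqref{tube} about $\lambda B$, using a frame that is constant along the segments in a thin collar of $\partial B$ and is orthonormal and normal away from $\partial B$. Close it with a copy of $\mathcal C$ in each normal $3$-space of $\lambda\,\partial B$. The result is $2\eps$-CMC by Lemma \ref{slow}, and $\eps$-CMC away from the caps.

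It contains $S$ as $a=\lambda b+\frac12\nu$, with normal $\nu$. As $\lambda\to\infty$ the slices tend to the round cylinder, and $\omega_S\to0$ for a convergent choice of frame. Graft along $S$ with a fixed small $\delta$. The new end is the tube about a collar in $\lambda A$. Continue it as the tube about all of $\lambda A$, with a frame independent of $t$ on a thin collar. This gives a closed $4\eps$-CMC hypersurface $M_\lambda$.

In balls of fixed radius, $M_\lambda$ subconverges smoothly to one of four models. Three are the products of $\R^{m-2}$ with a cylinder, with $\mathcal C$, and with a cylinder carrying one grafted branch. The fourth occurs at a double point. It is $\R^2\times S^1$ with two branches, which lie in opposite half-spaces by the antipodal condition. All four models are embedded, so $M_\lambda$ is embedded for large $\lambda$. In the slices, each branch can be isotoped to a straight tube meeting the cylinder in a rounded corner, without leaving its half-space. So $\lambda^{-1}M_\lambda$ is isotopic to the boundary of the union of tubular neighbourhoods described above.
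\end{proof}

\subsection{Winding an open book}

Let $m\geq3$ and let $(K,\theta)$ be an open book on $M$ with page $P$. Put $M^\circ=M\setminus K$ and $\cF=\ker d\theta$. On the end of $M^\circ$ we use coordinates $(k,t,\theta)$, where $k\in K$, $z=e^{i\theta}/t$ and $t\ge1$. Fix a vector field $V$ with $d\theta(V)=1$ that equals $\partial_\theta$ on the end.

An \emph{adapted pair} $(c,e)$ consists of a smooth map $c:M^\circ\to\R^{m+1}$ that immerses every page, and a smooth family of linear isometries $e_x$ from $\C$ onto the normal planes of the pages. We require that for large $t$
\[
c=t\kappa(k),\qquad e=e_k,
\]
where $\kappa:K\to S^m$ is an immersion. Then $E_k=e_k\oplus\kappa(k):\R^3\to\R^{m+1}$ is a normal frame of $\kappa$.

Given $\mu>0$, an odd number $N$ and a large number $\Lambda$, put $L=N/\mu$ and
\begin{align}
f&=Lc+\tfrac12\,e(e^{iN\theta})&&\text{away from }K,\label{bulk}\\
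f(k,p)&=\Lambda\kappa(k)+E_kY_N(p)&&\text{near }K.\label{core}
\end{align}
The two formulas agree under $p=(\Lambda-Lt)e^{i\theta}$, as long as $t$ is large and $\Lambda-Lt\ge r_N$. So $f$ is defined on the manifold obtained by cutting off the end of $M^\circ$ and gluing in $K$ times a disc. We identify this manifold with $M$ by a radial diffeomorphism.

Let $\Phi_N$ be the framing given away from $K$ by
\[
\xi+\alpha\one+\beta V\longmapsto dc(\xi)+e\big((\alpha+i\beta)e^{iN\theta}\big),\qquad \xi\in\cF,
\]
and near $K$ by $d\kappa\oplus E\Phi_{Y_N}$. The two expressions match after positive rescalings of the summands, which we suppress.

\begin{Prop}\label{wind}
Suppose that $\sup|dc(V)|/\mu$ is small in terms of $\eps$. For all large odd $N$, and then all large $\Lambda$, the map $f$ is a $2\eps$-CMC immersion whose framing is homotopic to $\Phi_N$.
\end{Prop}
\begin{proof}
Near $x_0\in M^\circ$ take coordinates $(y,\theta)$ with $V=\partial_\theta$. Substitute $y=y_0+\zeta/L$ and $\theta=\theta_0+\varphi/N$. After a linear change of $\zeta$ and a Euclidean motion, \eqref{bulk} differs by $O(1/N)$, with any number of derivatives on bounded sets, from
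\begin{equation}\label{model}
(\zeta,\varphi)\longmapsto\big(\zeta,\tfrac12e^{i(N\theta_0+\varphi)}\big)+\varphi\, b\ \in\ \R^{m-1}\times\C,\qquad b=dc_{x_0}(V)/\mu .
\end{equation}
This is uniform in $x_0$. On the conical end one rescales the coordinates of $K$ by $Lt$ instead of $L$.

The hypersurface \eqref{model} is the product of $\R^{m-1}$ with a plane curve whose curvature tends to $2$ as $b\to0$. So \eqref{bulk} is $\eps$-CMC for large $N$, and its framing is close to $\Phi_N$ after rescaling. The remaining region $|p|\le r_N$ is covered by Lemma \ref{slow} with $a=\Lambda\kappa$.
\end{proof}

\begin{Lem}\label{class}
$(1)$ Every framing $\Phi$ of $M$ is homotopic to $\Phi_1$ for some adapted pair.

$(2)$ There is an integer $j$ such that $\Phi_{2l+1}$ is homotopic to $\Phi_1+lj\tau$ for all $l$. If $m$ is odd, then $j=\pm\chi(P)$, with a sign depending only on $m$.
\end{Lem}
\begin{proof}
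(1) Over $K\times D^2$ a framing is determined up to homotopy by its restriction $TK\oplus\R^3\to\R^{m+1}$ to $K$. After orthonormalization this is a map $K\to S^m$, given by the last vector, covered by a monomorphism $TK\to TS^m$ with a normal $2$-frame. By Theorem \ref{SH} we may thus assume that $\Phi=d\kappa\oplus E\Phi_{Y_1}$ near $K$ for an immersion $\kappa$.

Away from $K$ define $e$ by $e((\alpha+i\beta)e^{i\theta})=\Phi(\alpha\one+\beta V)$. On a collar, $e=e_k$ and $\Phi|_\cF=d(t\kappa)$. Apply Theorem \ref{SH} relative to this collar, first on one page and then to the remaining interval of pages. This deforms $\Phi|_\cF$ to $dc|_\cF$ for a smooth map $c$. Carry $e$ along and orthonormalize it.

(2) Put $G_N=\Phi_1^{-1}\Phi_N$. Away from $K$ it fixes $\cF$ and rotates the plane of $\one$ and $V$ by $(N-1)\theta$. Near $K$ it fixes $TK$ and acts on $TD^2\oplus\R$ by a map $D^2\to GL^+(3)$. Since $\pi_2(GL^+(3))=0$, the automorphism $G_{2l+1}$ is homotopic to $G_3^l$.

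Add a trivial line to $TM\oplus\R$. Extend $TD^2\oplus\R$ to a subbundle of rank three over $M$, spanned away from $K$ by $\one$, $V$, and a vector that turns along a collar from $\partial_t$ into the new line. Then $G_3\oplus\id$ is the identity on a complement of this subbundle. The subbundle and its automorphism are pulled back from $D^2$, by the map that is the projection near $K$ and $e^{i\theta}$ elsewhere. Hence $G_3\oplus\id$ is homotopic to the identity, and Lemma \ref{stable} gives $j$.

Let $m$ be odd. Then $K$ has a nowhere vanishing vector field. Extend it to a field $U$ on $M$ that is independent of $z$ near $K$ and tangent to the pages. The difference of the degrees of $\Phi_3(\one)$ and $\Phi_1(\one)$ is the signed number of points where $G_3\one$ is a negative multiple of $\one+U$. These points are the zeros of $U$ on the two pages $\cos2\theta=-1$. Each is counted with its index, times a sign depending only on $m$. By the Poincar\'e--Hopf theorem the total is $\pm2\chi(P)$.
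\end{proof}

\begin{proof}[Proof of Theorem \ref{T4} for odd $m$]
Let $\Phi$ be the framing of the given immersion. Theorem \ref{OB}, Proposition \ref{wind} and Lemma \ref{class} give a $2\eps$-CMC immersion of $M$ with framing $\Phi+j'\tau$ for some $j'$.

The sphere $S^m$ has an open book whose page is a disc. It also has one with $\chi(P)=-3$, obtained by spinning the trefoil. To see this, remove from the trefoil open book of $S^3$ a small ball centred on the binding, and pull the rest back to $S^m=\partial(D^3\times D^{m-2})$. The page is $P_0\times S^{m-3}\cup[0,1]\times D^{m-2}$, where $P_0$ is a punctured torus. Its Euler characteristic is $-2+1-2$.

So for all large $l_1,l_2$ there are $2\eps$-CMC spheres whose framings differ from the round one by $\pm l_1\tau$ and $\mp3l_2\tau$. Choose $l_1,l_2$ with $j'\pm(l_1-3l_2)=0$ and apply Corollary \ref{sum} twice.
\end{proof}

\subsection{Even dimensions}

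\begin{proof}[Proof of Theorem \ref{T4} for even $m\ge4$]
Let $\Phi$ be the framing of the given immersion. There are four steps. The constants are chosen in the order $\mu,\delta_0,\eta,N,\delta,\Lambda,\lambda_1$.

\medskip
\textbf{Step 1. Reduction to an open book.}
Perform surgery on disjoint circles that generate $\pi_1(M)$. This gives a simply connected manifold $M'$ with
\[
M=(M'\setminus S\times D^2)\cup(W\times S^1),
\]
where $W$ is a union of $(m-1)$-discs and $S=\partial W$.

Let $\Phi'$ be a framing of $M'$, independent of the $D^2$-coordinate near $S$. Let $F:TW\oplus\R^2\to\R^{m+1}$ be a trivialization that agrees with $\Phi'$ along $S$. Here the inner normal of $S$ in $W$ corresponds to $\one$, and $\R^2$ to the normal plane of $S$ in $M'$. These data define a framing $[\Phi',F]$ of $M$. It is $\Phi'$ outside $S\times D^2$. On a collar $S\times(\text{annulus})$ it is $\Phi'|_S\circ(\id\oplus\Phi_R)$, where $R=\cN_\delta0$ is the plane with a half-cylinder attached. On $W\times S^1$ it is $F$ composed with the framing of the round circle.

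We can arrange that $\Phi$ is homotopic to some $[\Phi',F]$. Indeed, the formulas identify $TM\oplus\R$, over the union of the collar and $W\times S^1$, with the pull-back of $TW\oplus\R^2$. There $\Phi$ is homotopic to a pull-back precisely when its restriction to each circle is a contractible loop of matrices. Since $\pi_1(SO(m-1))\to\pi_1(SO(m+1))$ is onto, this holds for a suitable choice of the normal framings of the circles. The pull-back defines $F$, and $F|_S$ extends $\Phi$ over $S\times D^2$.

Thus $M'$ is framed, so it is spin and has signature zero. If $m\geq6$ it has an open book $(K,\theta)$ by Theorem \ref{OB}. If $m=4$ we include enough trivial circles in the surgery. Each adds a summand $S^2\times S^2$, and Wall's theorem gives an open book. We shall take $N\equiv1\pmod4$, so that $\Phi_N$ is homotopic to $\Phi_1$ by Lemmas \ref{stable} and \ref{class}.

\medskip
\textbf{Step 2. Making $S$ almost tangent to the pages.}
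Make $S$ transverse to $K$ and put $Z=S\cap K$. We may assume that $S=Z\times D^2$ near $K$. The normal framing of $S$ gives a tubular neighbourhood $Z\times\C\subset K$ with coordinates $(q,w)$. After an isotopy, $S$ is a graph $w=w(z)$ over $|z|\le1$, with $w=e^{i\theta}$ near $|z|=1$. All such graphs are isotopic relative to the boundary, and we postpone the choice. For now let $S_\infty\subset M'\setminus K$ be the submanifold that agrees with $S$ outside the end and is given by $w=e^{i\theta}$ on the whole end.

We choose $V$ nowhere tangent to $S_\infty$, as follows. The normal bundle of $S_\infty$ is trivialized, on the end by $w-e^{i\theta}$. In this trivialization $\partial_\theta$ is the section $n=-ie^{i\theta}$, which is defined on all of $S_\infty$. After a compactly supported perturbation, $\theta|_{S_\infty}$ has finitely many critical points. At these points $d\theta$ is a non-zero functional on the normal plane, and we rotate $n$ near them so that $d\theta(n)>0$. The vectors with $d\theta=1$ that project to a positive multiple of $n$ form convex sets with local sections. A partition of unity gives $V$.

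Take an adapted pair with $\Phi_1$ homotopic to $\Phi'$. Fix $\mu$ so that $(1+\sup|dc(V)|)/\mu$ is as small as Proposition \ref{wind} requires. We claim that for every $\eta>0$ the pair can be deformed on a compact set, changing $dc(V)$ by at most $1$, so that
\begin{equation}\label{slope}
\mu\,|d\theta(\xi)|\le\eta\,|dc(\xi')|\qquad\text{for all }\xi\in TS_\infty,\quad \xi':=\xi-d\theta(\xi)V .
\end{equation}
On the conical end, the relation $w=e^{i\theta}$ gives $|dc(\xi')|\ge c_0t|d\theta(\xi)|$ with $c_0>0$. So \eqref{slope} holds with $\eta/2$ outside a compact set. Since $\xi\mapsto\xi'$ is injective, it suffices to make the metric of the pages large on that set.

For this we use Nash's twist \cite{Na}. In a flow box of $V$ let $h$ satisfy $Vh=0$, let $\varrho$ have compact support, and put $\tilde c=c+\lambda^{-1}\varrho\,e(e^{i\lambda h})$. Then
\[
d\tilde c=dc+\varrho\,e(ie^{i\lambda h})\,dh+O(1/\lambda).
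\]
Up to $O(1/\lambda)$, this adds $\varrho^2dh^2$ to the metric of the pages and leaves $dc(V)$ unchanged. Scaling $\varrho$ to zero gives a homotopy through maps that immerse the pages, along which we carry $e$. Finitely many such twists prove the claim.

\medskip
\textbf{Step 3. Grafting along $S$.}
Let $f$ be the immersion of $M'$ given by Proposition \ref{wind}. Having applied that proposition with $\eps/2$, we may assume that $f$ is $\eps$-CMC.

Consider first $S_\infty$ in the hypersurface \eqref{bulk}. Project $df(V)$ to the normal space of $f|_{S_\infty}$ and normalize it. Complete it to an orthonormal pair tangent to $f$ and normal to $S_\infty$, positive for the trivialization of Step 2. Rotate this pair by $-\theta$, and call the result $(n_1,n_2)$. On the end it is homotopic to the frame given by $w$, because $V$ represents $-ie^{i\theta}$.

In the coordinates of \eqref{model}, $S_\infty$ converges as $N\to\infty$ to $\{(\zeta,\ell(\zeta)):\zeta\in\Pi\}$, uniformly in $x_0$. Here $\Pi\subset\R^{m-1}$ is a hyperplane, and $\ell$ is linear with $|\ell|\le\eta$ by \eqref{slope}. The rotation by $-\theta$ becomes constant. The limiting frames and slices depend smoothly on $(b,\Pi,\ell)$ and two angles, and these parameters range over a compact set. For $\ell=0$ everything is invariant under translations along $\Pi$, so $\omega_S=0$. Hence there is $C=C(m)$ such that, for small $\eta$ and large $N$, the slices are defined for $|x|\le1/C$ and
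\begin{equation}\label{est}
\|u_s\|_{C^3}\le C,\qquad\omega_S\le C\eta\qquad\text{on }S_\infty .
\end{equation}
Let $\delta_0=\delta_0(2C,\eps)$. Choose $\eta$ so small that Lemma \ref{graft} applies with $\delta\equiv\delta_0$. Then fix $N$.

Now we complete $S$ across the binding, in the coordinates of \eqref{core}. Choose smooth functions $\alpha,\beta$ on $[0,3]$ such that
\begin{itemize}
\item $\alpha(\rho)=\rho/2$ on $[0,\frac32]$, $\alpha>0$ on $(0,3]$, and $\alpha=1$ on $[2,3]$;
\item $\beta=0$ on $[0,1]$, $\beta'>0$ on $(1,3]$, and $\beta(3)=\frac12$.
\end{itemize}
Put $r=2r_N+2$. For $s=(q,\rho e^{i\theta})\in Z\times\{\rho\le3\}$ let
\[
k(s)=\big(q,\alpha(\rho)e^{i\theta}\big),\qquad p(s)=\big(r\rho+\Lambda\beta(\rho)\big)e^{i\theta}.
\]
This is a graph $w=w(p)$, and it lies in $S_\infty$ for $\rho\ge2$. We take it as the missing part of $S$. On this part,
\[
a(s)=\Lambda a_0(s)+E_{k(s)}Y_N(r\rho e^{i\theta}),\qquad a_0=(1-\beta)\,\kappa\circ k .
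\]
The map $a_0$ does not depend on $\Lambda$. It is an immersion: for $\rho\le\frac32$ because $k$ is one, and for $\rho>1$ because $\beta'>0$ and $\alpha>0$.

Near $a(s)$ the hypersurface is parametrized by
\[
(\zeta,p')\longmapsto\Lambda(1-\beta(\rho))\,\kappa(k')+E_{k'}Y_N(p'),\qquad k'=\exp_{k(s)}(\zeta/\Lambda),
\]
with $p'$ near $r\rho e^{i\theta}$. After subtracting $a(s)$, this is a smooth function of $(s,\zeta,p',1/\Lambda)$ up to $1/\Lambda=0$, where it becomes the product of $d\kappa(T_{k(s)}K)$ with $Y_N$. So the normal planes of $S$ in $f$ converge smoothly as $\Lambda\to\infty$, and so does the frame $(n_1,n_2)$ on $2\le\rho\le3$. Being homotopic to the frame given by $w$, it extends over $\rho\le3$, and we choose smoothly convergent extensions. Then the slices converge smoothly on the fixed compact manifold $Z\times\{\rho\le3\}$. The metric induced by $a$ is asymptotic to $\Lambda^2$ times that of $a_0$. Hence $\omega_S\to0$ there.

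For $\rho\ge\frac12$ the limit hypersurface is $\R^{m-1}$ times a circle, and $a_0$ is tangent to the flat factor. So the limit slices there are round cylinders, and $\delta_0$ is admissible for them. Choose a smooth function $0<\delta\le\delta_0$, independent of $\Lambda$, that equals $\delta_0$ outside $\{\rho<1\}$ and is small enough for the limit slices on $\{\rho\le\frac12\}$. Its derivatives in the metric of $a$ tend to zero as $\Lambda\to\infty$.

In all the limits above $S$ appears as a single sheet, so the discs $|x|\le\delta(s)$ form a tubular neighbourhood of $S$. Fix a large $\Lambda$ and graft along $S$. By Lemma \ref{graft} the result is $4\eps$-CMC. The frame $(n_1,n_2)$ is homotopic to the normal framing of Step 1, since the components of $S$ are simply connected.

\medskip
\textbf{Step 4. Closing the new end.}
The grafted hypersurface ends in $a(s)+\hat E_s(\frac12e^{i\vartheta},x_3)$. Before closing it we dilate $a$. Fix a closed plane curve in $\R^3$ that contains a segment of the axis of the half-cylinder and whose tube of radius $\frac12$ is $\eps$-CMC. Let the half-cylinder run around this tube an even number of times and then continue up the axis. Call the resulting surface $y$.

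The tube is compact and depends only on $\eps$. We may therefore assume that $\eta$ and $1/\Lambda$ were chosen so small that Lemma \ref{slow} makes $\lambda a+\hat Ey$ a $2\eps$-CMC hypersurface for every constant $\lambda\ge1$. Here we use that $\omega$ decreases as $\lambda$ grows. Given $\lambda_1$, let $\lambda$ increase along the tube from $1$ to $\lambda_1$. With enough turns it varies so slowly that, by compactness, the hypersurface stays $2\eps$-CMC. It now ends in
\begin{equation}\label{end}
\lambda_1a(s)+x_3\nu(s)+\tfrac12(n_1\cos\vartheta+n_2\sin\vartheta),
\end{equation}
at a height $x_3$ independent of $\lambda_1$.

Since $\Phi_f$ is homotopic to $\Phi'$, we may deform $(\Phi',F)$ so that $\Phi'=\Phi_f$ and $F=da\oplus\hat E$ along $S$. By Theorem \ref{SH} there is an immersion $A:W\to\R^{m+1}$, equal to $a(s)+t\nu(s)$ on a collar, with a normal frame extending $(n_1,n_2)$, that represents $F$ relative to $S$. Change the frame slightly so that it is independent of $t$ on a thin collar. For large $\lambda_1$ the tube \eqref{tube} about $\lambda_1A$ is $\eps$-CMC and continues \eqref{end}. We obtain a $4\eps$-CMC immersion of $M$.

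By Lemma \ref{slow}, its framing on the grafted part is homotopic to $\Phi_f|_S$ composed with the framings of the fibre surfaces. The even number of turns contributes a contractible loop in $SO(3)$. Scaling $u_s$ to zero and deforming $\delta$ to a constant turns $\cN_{\delta(s)}u_s$ into $R$. So the framing is homotopic to $[\Phi',F]$, and hence to $\Phi$. Theorem \ref{SH} completes the proof.
\end{proof}

\section{Proof of Theorems \ref{T1}--\ref{T3} and Corollary \ref{C}}\label{S5}

\subsection{From approximate to exact solutions}

We need a parametric form of the approximation theorem of Kazdan and Warner \cite{KW}. It is proved in the Appendix.

\begin{Lem}\label{rearr}
Let $H\in C^0(M)$ be non-constant and let $1\le p<\infty$. Let $h_q\in C^0(M)$ be a continuous family over a compact space, with values in $[\min H,\max H]$. For every $\eta>0$ there is a continuous family of diffeomorphisms $\phi_q$, isotopic to the identity, with $\|H\circ\phi_q-h_q\|_{L^p}<\eta$ for all $q$.
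\end{Lem}

\begin{Prop}\label{exact}
Let $f:M\to\R^{m+1}$ be an immersion, and let $H\in C^\infty(M)$ satisfy
\begin{equation}\label{range}
\min H<H_f<\max H\qquad\text{on }M.
\end{equation}
Then there are a function $u\in C^\infty(M)$, arbitrarily small in $C^1$, and a diffeomorphism $\phi$ isotopic to the identity, such that $H_{f+u\nu}=H\circ\phi$. If $m=2$ and $u\mapsto\ft(f+u\nu)$ has surjective differential at $0$, we can also require $\ft(f+u\nu)=\ft(f)$.
\end{Prop}
\begin{proof}
Fix $p>m$. The map $\mathcal H(u)=H_{f+u\nu}$ is of class $C^1$ from a neighbourhood of $0\in W^{2,p}$ to $L^p$. Its differential is elliptic, hence Fredholm. The constraint on $\ft$, if present, defines a submanifold of finite codimension, on which $\mathcal H$ is still Fredholm. Pass to a further submanifold $\mathcal M$ through $0$ that is complementary to the kernel. Choose a finite-dimensional complement $\mathcal K\subset C^\infty(M)$ of $d\mathcal H(T_0\mathcal M)$.

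By the inverse function theorem, every $h$ near $H_f$ in $L^p$ can be written as
\[
h=\mathcal H(u(h))+k(h)
\]
with unique small $u(h)\in\mathcal M$ and $k(h)\in\mathcal K$. Both are Lipschitz functions of $h$. By uniqueness, $k(H_f+q)=q$ for small $q\in\mathcal K$.

Let $B\subset\mathcal K$ be a closed ball about $0$ of small radius $r$. By \eqref{range}, Lemma \ref{rearr} applies to $h_q=H_f+q$, $q\in B$. If $\eta$ is small compared with $r$, then $|k(H\circ\phi_q)-q|\le r$ on $B$. So $q\mapsto q-k(H\circ\phi_q)$ maps $B$ continuously to itself, and it has a fixed point by Brouwer's theorem. At this point $k(H\circ\phi_q)=0$. Thus $u=u(H\circ\phi_q)$ solves $\mathcal H(u)=H\circ\phi_q$. We have $\|u\|_{W^{2,p}}=O(r)$, and $u$ is smooth by elliptic regularity.
\end{proof}

\subsection{The existence results}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T3}]
After reversing the normal and the sign of $H$ if necessary, we can choose $c>0$ in $(\min H,\max H)$. Take an $\eps$-CMC immersion from Theorem \ref{T4} and dilate it by $1/c$. For small $\eps$ the result $f$ satisfies \eqref{range}. With $u$ and $\phi$ from Proposition \ref{exact}, the immersion $(f+u\nu)\circ\phi^{-1}$ has mean curvature $H$ and is regularly homotopic to $f_0$.

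For Theorem \ref{T3}, start from Proposition \ref{surf} and keep $\ft$ fixed. Then $f+u\nu$ becomes conformal after composition with a diffeomorphism $\phi'$ isotopic to the identity. Its mean curvature is then $H\circ\phi\circ\phi'$. The spinorial Weierstra\ss\ representation gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We first show that the conditions are necessary. An embedding has $H>0$ at a point farthest from the origin. If $H$ is constant, the image is a round sphere by Alexandrov's theorem \cite{Ax}.

Suppose that $H\ge0$. We recall why $\Omega$ is then thin, compare \cite{LM1}. A short mean curvature flow makes $H>0$. A generic height function builds $\Omega$ by attaching a handle at each critical point on $\partial\Omega$ where $\Omega$ lies above the boundary. The index of the handle is the Morse index of the point. The Hessian there has trace $2H>0$, so the index is at most $m-1$.

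Now we show sufficiency. Positive constants are realized by round spheres. If $H$ changes sign, a large dilate of $f_0$ satisfies \eqref{range}. If $\Omega$ is thin and $H$ is non-constant and positive somewhere, a dilate of the embedding from Proposition \ref{emb} satisfies \eqref{range}. In both cases Proposition \ref{exact} applies. Since $u$ is small in $C^1$, the map $(f+u\nu)\circ\phi^{-1}$ is an embedding isotopic to $f_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Necessity follows by looking at a point farthest from the origin. For immersions, non-constant functions are covered by Theorem \ref{T1}. Non-zero constants are realized by round spheres and by the surfaces of Wente \cite{We} and Kapouleas \cite{Ka1,Ka2}. For embeddings of $S^m$ and non-constant $H$, apply Proposition \ref{exact} to a round sphere of suitable radius.
\end{proof}

\section{Appendix: Proof of Lemma \ref{rearr}}

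There may be no path from a minimum to a maximum along which $H$ is monotone. So a point where $H$ takes a given value cannot always be chosen continuously in that value. We use many choices that jump at different values.

Fix $\delta>0$ and an integer $J>1/\delta$. Let $\gamma:[0,1]\to M$ be an embedded arc from a minimum point of $H$ to a maximum point. There are continuous functions $\sigma_1,\dots,\sigma_J:[\min H,\max H]\to[0,1]$ such that, for each $y$,
\begin{equation}\label{sel}
|H(\gamma(\sigma_j(y)))-y|<\delta\qquad\text{for all but at most one }j.
\end{equation}
To obtain them, choose step functions that satisfy the inequality everywhere and have pairwise disjoint sets of jumps. Then interpolate in small disjoint neighbourhoods of the jumps.

Triangulate $M$ so finely that every $h_q$ oscillates by less than $\delta$ on each simplex, and pick a point $x_i$ in the $i$-th top-dimensional simplex. Cut this simplex into $J$ slices of equal volume. In the interior of the $j$-th slice choose a smooth closed ball $D_{ij}$. We can do this so that the complement of all the balls has volume less than $\delta$.

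Take a neighbourhood $(-1,2)\times B^{m-1}$ of the arc, with $\gamma(x)=(x,0)$. Since $m\ge2$, there are disjoint balls $B_{ij}\subset B^{m-1}$ with centres $b_{ij}$ as close to $0$ as we wish. Let $X_{ij}$ be a vector field with compact support in $(-1,2)\times B_{ij}$ that equals $\partial_x$ near $[0,1]\times\{b_{ij}\}$. Since $M$ is connected and $m\geq2$, some diffeomorphism $\phi_0$ isotopic to the identity carries each $D_{ij}$ into an arbitrarily small neighbourhood of $(0,b_{ij})$. Put
\[
\phi_q=\exp\Big(\sum_{i,j}\sigma_j(h_q(x_i))\,X_{ij}\Big)\circ\phi_0 .
\]
This depends continuously on $q$ and maps $D_{ij}$ close to $\gamma(\sigma_j(h_q(x_i)))$. By \eqref{sel}, we have $|H\circ\phi_q-h_q|<3\delta$ on all the $D_{ij}$, with at most one exception in each simplex. The set where the inequality fails has volume at most $\delta(1+\vol M)$, and on it the difference is at most $\max H-\min H$. The lemma follows by taking $\delta$ small. \qed

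\begin{thebibliography}{99}\small
\bibitem{Al} J. W. Alexander, A lemma on systems of knotted curves, Proc. Nat. Acad. Sci. USA 9 (1923), 93--95.
\bibitem{Ax} A. D. Alexandrov, A characteristic property of spheres, Ann. Mat. Pura Appl. 58 (1962), 303--315.
\bibitem{AHO} B. Ammann, E. Humbert, M. Ould Ahmedou, An obstruction for the mean curvature of a conformal immersion $S^n\to\R^{n+1}$, Proc. Amer. Math. Soc. 135 (2007), 489--493.
\bibitem{An} M. T. Anderson, Conformal immersions of prescribed mean curvature in $\R^3$, arXiv:1204.5225.
\bibitem{AP} M. Artebani, G. P. Pirola, Algebraic functions with even monodromy, Proc. Amer. Math. Soc. 133 (2005), 331--341.
\bibitem{EM} Y. Eliashberg, N. Mishachev, Introduction to the $h$-principle, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.
\bibitem{Fr} T. Friedrich, On the spinor representation of surfaces in Euclidean 3-space, J. Geom. Phys. 28 (1998), 143--157.
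\bibitem{Gl} H. Gluck, The generalized Minkowski problem in differential geometry in the large, Ann. of Math. 96 (1972), 245--276.
\bibitem{Hi} M. W. Hirsch, Immersions of manifolds, Trans. Amer. Math. Soc. 93 (1959), 242--276.
\bibitem{HTY} W.-Y. Hsiang, Z.-H. Teng, W.-C. Yu, New examples of constant mean curvature immersions of $(2k-1)$-spheres into Euclidean $2k$-space, Ann. of Math. 117 (1983), 609--625.
\bibitem{Is} T. Isobe, A perturbation method for spinorial Yamabe type equations on $S^m$ and its application, Math. Ann. 355 (2013), 1255--1299.
\bibitem{IX} T. Isobe, T. Xu, Solutions of spinorial Yamabe-type problems on $S^m$: perturbations and applications, arXiv:2304.02807.
\bibitem{Ka1} N. Kapouleas, Compact constant mean curvature surfaces in Euclidean three-space, J. Differential Geom. 33 (1991), 683--715.
\bibitem{Ka2} N. Kapouleas, Constant mean curvature surfaces constructed by fusing Wente tori, Invent. Math. 119 (1995), 443--518.
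\bibitem{KW} J. L. Kazdan, F. W. Warner, Existence and conformal deformation of metrics with prescribed Gaussian and scalar curvatures, Ann. of Math. 101 (1975), 317--331.
\bibitem{KS} R. Kusner, N. Schmitt, The spinor representation of surfaces in space, arXiv:dg-ga/9610005.
\bibitem{LM1} H. B. Lawson, M.-L. Michelsohn, Embedding and surrounding with positive mean curvature, Invent. Math. 77 (1984), 399--419.
\bibitem{LM2} H. B. Lawson, M.-L. Michelsohn, Approximation by positive mean curvature immersions: frizzing, Invent. Math. 77 (1984), 421--426.
\bibitem{LT} T. Li, Z. Tang, Blow-up analysis and compactness for critical Dirac equations on $\mathbb S^n$, arXiv:2610.33507.
\bibitem{Na} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954), 383--396.
\bibitem{Pi} U. Pinkall, Regular homotopy classes of immersed surfaces, Topology 24 (1985), 421--434.
\bibitem{Qu} F. Quinn, Open book decompositions, and the bordism of automorphisms, Topology 18 (1979), 55--73.
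\bibitem{St} N. Steenrod, The topology of fibre bundles, Princeton University Press, 1951.
\bibitem{Ta} I. A. Taimanov, Modified Novikov--Veselov equation and differential geometry of surfaces, Amer. Math. Soc. Transl. Ser. 2, 179 (1997), 133--151.
\bibitem{Wa} C. T. C. Wall, On simply-connected 4-manifolds, J. London Math. Soc. 39 (1964), 141--149.
\bibitem{We} H. C. Wente, Counterexample to a conjecture of H. Hopf, Pacific J. Math. 121 (1986), 193--243.
\bibitem{Wi} H. E. Winkelnkemper, Manifolds as open books, Bull. Amer. Math. Soc. 79 (1973), 45--51.
\bibitem{Xu1} T. Xu, Conformal embeddings of $S^2\to\R^3$ with prescribed mean curvature: A variational approach, arXiv:1810.03874.
\bibitem{Xu2} T. Xu, Energy gaps for critical Dirac equations on spheres, arXiv:2611.16355.
\end{thebibliography}

\end{document}
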